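\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title{Asymptotics for hole probabilities of determinantal gases\\ in arbitrary complex dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

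\begin{document}
\maketitle

\begin{abstract}
We consider the determinantal point process defined by the $n$th power of a positive line bundle on a compact complex manifold of dimension $m$. For every hole with smooth boundary, we prove that the logarithm of the hole probability is $C_1n^{m+1}+C_2n^m\log n+C_3n^m+\cO(n^{m-c})$, with explicit coefficients and $c>0$. No symmetry, convexity or topological condition is imposed on the hole. The same expansion holds for bulk holes of weighted polynomial ensembles in $\C^m$, which for $m=1$ are the random normal matrix models.
\end{abstract}

\section{Introduction and statement of results}

The eigenvalues of a random normal matrix form the determinantal process attached to a space of weighted polynomials in one variable. The construction extends to polynomials in $m$ variables and to sections of line bundles. A basic question about these gases is how unlikely it is that a fixed region is empty.

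Precise answers have largely relied on rotation invariance, which turns the probability into a product of one-dimensional integrals. For $m\geq2$ there is a second obstacle. The displaced particles are governed by a degenerate complex Monge--Amp\`ere equation, whose solution is in general not smooth, so that semiclassical expansions are unavailable in the hole. In this paper we determine all terms down to the order of the number of particles, for every smooth hole and in every dimension.

\subsection{Background and related work}

\paragraph{Hole probabilities in the plane.}
Forrester \cite{Fo} expanded the probability that a disk contains no Ginibre eigenvalue. Charlier \cite{Ch1} reached the constant term for centered disks and annuli, and general radial potentials were treated by Allard, Forrester, Lahiry and Shen \cite{AFLS} and by Noda \cite{No}. The latter work is our starting point. For holes of general shape, Adhikari and Reddy \cite{AR}, Adhikari \cite{Ad} and Charlier \cite{Ch2} found the leading term by means of balayage.

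\paragraph{Higher dimensions.}
The leading term follows from the theorem of Berman and Boucksom on Gram determinants \cite{BB}; see also the large deviation principles of Berman \cite{Be2} and Eum \cite{Eu}. The hole probability is the determinant of a Toeplitz operator whose symbol is an indicator function, and Finski \cite{Fi} found the leading logarithmic distribution of its small eigenvalues. The leading behavior of the Bergman kernel on a class of pseudoconcave domains was obtained by Berman \cite{Be1}, where the boundary measure in \eqref{mass} already appears. To our knowledge, for $m\geq2$ no term beyond the first was known for a general hole.

\paragraph{Methods from K\"ahler geometry.}
We use Tian's peak sections \cite{Ti}, Berndtsson's convexity theorem \cite{Bn}, and the comparison of Bergman geodesics with Monge--Amp\`ere geodesics, which goes back to Donaldson \cite{Do} and Phong and Sturm \cite{PS}. The link between such convexity and entropy comes from Berman and Berndtsson \cite{BeBe}. Regularization by an Aubin--Yau equation is due to Berman \cite{Be3}, and Darvas and Zhang \cite{DZ} use it to approximate entropy.

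\subsection{The model and the hard wall}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\alpha^{[k]}=\alpha^k/k!$, and let $dA$ be $\pi^{-m}$ times Lebesgue measure on $\C^m$. Let $X$ be a compact connected complex manifold of dimension $m\geq1$. Let $L$ be a holomorphic line bundle on $X$ with a smooth metric, written locally as $e^{-Q}$, such that $\omega:=dd^cQ>0$. Put $\mu:=\omega^{[m]}$.

Let $H_n$ be the space of holomorphic $m$-forms with values in $L^n$. Its dimension is $N=n^m\mu(X)+\cO(n^{m-1})$. A form $s=f\,dz_1\wedge\dots\wedge dz_m$ defines the measure $|s|^2:=|f|^2e^{-nQ}dA$ on $X$. For an orthonormal basis $(s_k)$ of $H_n$, the gas is the probability measure $\frac1{N!}|\det(s_k(x_l))|^2$ on $X^N$.

\begin{assumption}\label{ass}
The hole is $U=\{\rho>0\}$, where $\rho$ is smooth, $\Sigma:=\{\rho=0\}$ is nonempty, and $|\partial\rho|_\omega^2:=\sum Q^{k\bar l}\rho_k\rho_{\bar l}=1$ on $\Sigma$.
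\end{assumption}

Put $K:=X\setminus U$. By Andr\'eief's identity, the probability that $U$ is empty is
\[
\mathcal P_n[U]=\det\Bigl(\int_Ks_k\bar s_l\Bigr)_{k,l=1}^N .
\]

A function $\chi$ is $\omega$-psh if $Q+\chi$ is plurisubharmonic. For bounded $\omega$-psh $\chi$, write $\omega_\chi:=\omega+dd^c\chi$ and $\MA(\chi):=\omega_\chi^{[m]}$. The substitute for balayage is the envelope
\begin{equation}\label{env}
u:=\sup\{\chi:\ \chi\text{ is $\omega$-psh on $X$},\ \chi\leq0\text{ on }K\}.
\end{equation}
It is $\omega$-psh, nonnegative and zero on $K$, and it solves $\MA(u)=0$ in $U$. It is also Lipschitz continuous \cite[Theorem B]{Bo}: on $\overline U$ it is the limit as $\epsilon\to0$ of the smooth solutions of $\MA(u_\epsilon)=\epsilon\mu$, $u_\epsilon|_\Sigma=0$ given by \cite{Gu}, whose gradients are bounded by \cite{Bl}.

Let $dS:=d^c\rho\wedge\omega^{[m-1]}$ be the surface measure on $\Sigma=\partial K$. Let $\kappa_1,\dots,\kappa_{m-1}$ be the eigenvalues of $dd^c\rho$ with respect to $\omega$ on the complex tangent space of $\Sigma$, and define
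\[
J(x,t):=\prod_{k=1}^{m-1}\bigl(1+t\kappa_k(x)\bigr),\qquad x\in\Sigma .
\]

\begin{proposition}[The envelope at the wall]\label{prop}
There is a positive Lipschitz function $\sigma$ on $\Sigma$, extended constantly along normals, such that, uniformly as $\rho\downarrow0$,
\[
u=\sigma\rho+o(\rho),\qquad u\geq\sigma\rho-C\rho^{4/3}.
\]
Moreover, $1+\sigma\kappa_k\geq0$ for all $k$, and
\begin{equation}\label{mass}
\int_\Sigma\int_0^{\sigma}J\,dt\,dS=\mu(U).
\end{equation}
\end{proposition}

\subsection{Main results}

\begin{theorem}[Compact manifolds]\label{main}
Under Assumption~\ref{ass}, there is $c=c(m)>0$ such that, as $n\to\infty$,
\begin{equation}\label{expansion}
\log\mathcal P_n[U]=C_1n^{m+1}+C_2n^m\log n+C_3n^m+\cO(n^{m-c}),
\end{equation}
where $C_1,C_2,C_3$ are given in \eqref{C12} and \eqref{C3}.
\end{theorem}

Now let $Q:\C^m\to\R$ be continuous, with $\liminf_{|z|\to\infty}Q(z)/\log|z|^2>1$. The polynomial ensemble is defined as above, with $H_n$ the polynomials of degree less than $n$ in $L^2(e^{-nQ}dA)$. Let $\check Q$ be the largest plurisubharmonic minorant of $Q$ which is at most $\log|z|^2+\cO(1)$ at infinity.

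\begin{theorem}[Polynomial ensembles]\label{poly}
Let $U\subset\C^m$ be a bounded open set with smooth boundary. Suppose that, in a neighborhood of $\overline U$, the potential $Q$ is smooth, strictly plurisubharmonic and equal to $\check Q$. Then \eqref{expansion} holds, with $\omega=dd^cQ$ and with $u$ the solution of $\MA(u)=0$ in $U$, $u=0$ outside $U$.
\end{theorem}

\begin{remark}
The coefficient $C_2$ depends only on the mass of the hole. In the radial planar case, \cite{Ch1,No} also give the terms of order $\sqrt n$, $\log n$ and $1$. Our error term does not reach their analogues; the next term is expected to have order $n^{m-1/2}$.
\end{remark}

\subsection*{Organization of the paper}

Section~\ref{s2} lists the coefficients. Section~\ref{s3} proves Proposition~\ref{prop}, reduces Theorem~\ref{main} to two auxiliary theorems, and estimates the one-point measure. The auxiliary theorems are proved in Sections~\ref{s4} and~\ref{s5}, and Theorem~\ref{poly} in Section~\ref{s6}.

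\section{List of coefficients}\label{s2}

\subsection{Energy and wall functionals}

For bounded $\omega$-psh $\chi$ and a smooth closed real $(1,1)$-form $\alpha$, define
\[
\E(\chi):=\frac1{(m+1)!}\sum_{k=0}^m\int\chi\,\omega_\chi^k\wedge\omega^{m-k},\qquad
\E^\alpha(\chi):=\frac1{m!}\sum_{k=0}^{m-1}\int\chi\,\alpha\wedge\omega_\chi^k\wedge\omega^{m-1-k}.
\]
Their differentials are $\MA(\chi)$ and $\alpha\wedge\omega_\chi^{[m-1]}$, and $\E$ is concave \cite{GZ}. Both functionals are Lipschitz for the supremum norm $\|\cdot\|_\infty$; for $\alpha\geq0$ the constant depends only on cohomology classes. Write $\Ric(\omega):=-dd^c\log\det(Q_{k\bar l})$. Then
\begin{align}
C_1&:=-\E(u),\qquad C_2:=-\tfrac12\mu(U),\label{C12}\\
C_3&:=\frac12\E^{\Ric(\omega)}(u)-\int_\Sigma\int_0^{\sigma(x)}J(x,t)\log\Bigl(t\sqrt{2\pi J(x,t)}\Bigr)\,dt\,dS(x).\label{C3}
\end{align}

\subsection{Examples}

\paragraph{Random normal matrices.}
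For $m=1$ we have $J=1$ and $dS=\sqrt{\Delta Q}\,|dz|/2\pi$, where $\Delta=\partial\bar\partial$. The measure $\nu:=\sigma\,dS$ is the balayage of $\mu|_U$ onto $\Sigma$. Green's formula gives
\[
C_3=\frac12\int_U\log\Delta Q\,d\mu-\int_\Sigma\log\frac{d\nu}{|dz|}\,d\nu+\Bigl(1-\frac32\log2\pi\Bigr)\mu(U).
\]
For centered disks and annuli this agrees with \cite{No}.

\paragraph{Ellipsoids.}
Let $Q=|z|^2$ and let $U=\{q<1\}$ lie in the bulk, where $q$ is any positive real quadratic form. Then $u=(1-q)/\lambda$ in $U$, where $\lambda$ is the largest eigenvalue of $(q_{k\bar l})$. For a ball of radius $r$ we get
\[
C_1=-\frac{r^{2m+2}}{(m+1)(m+1)!},\qquad
C_3=\frac{r^{2m}}{m!}\Bigl(\sum_{k=1}^m\frac1k+\frac{m-1}{2m}-\log(r\sqrt{2\pi})\Bigr).
\]

\section{Proof strategy and preliminary asymptotic expansions}\label{s3}

We first show that the slope of $u$ at the wall is regular. This allows us to spread almost all the mass on the wall into a thin smooth layer of $K$. The cost of doing so is local and can be computed. After that, only a polynomially small mass lies on $\overline U$, and we control its effect by two convexity inequalities which need no smoothness of $u$.

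\subsection{The envelope near the wall}

Let $r$ be a defining function of $U$ and let $x\in\Sigma$. Choose coordinates $z=(z',z_m)$ centered at $x$ such that $r=2\re z_m+\cO(|z|^2)$ and $z'$ is $\omega$-orthonormal on $\{z_m=0\}$ at $x$. The $z_m$-axis may be any transversal complex line. On $\{\re z_m=0\}$, the quadratic part of $r$ is $\ell(z')+2\re p(z)$, where $\ell$ is the Levi form of $r$ and $p$ is holomorphic. Replacing $z_m$ by $z_m+p$, we obtain \emph{adapted coordinates}:
\begin{equation}\label{adapted}
r=(1+\lambda(z))Y+\cO(|z|^3),\qquad Y:=2\re z_m+\ell(z'),
\end{equation}
with $\lambda$ real linear. For $\xi=(\xi',\xi_m)\in\C^{m-1}\times\R$, the holomorphic map
\[
T_\xi(z):=\bigl(z'+\xi',\ z_m+i\xi_m-\ell(z',\xi')-\tfrac12\ell(\xi')\bigr)
\]
preserves $Y$. We use these maps as Bedford and Taylor \cite{BT} use automorphisms of the ball.

\begin{proof}[Proof of Proposition~\ref{prop}]
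We may take $\rho$ to be a multiple of the signed distance near $\Sigma$. Write nearby points as $(x,y)$, with $x\in\Sigma$ the nearest point and $y=\rho$. Since $\epsilon\rho_+$ is $\omega$-psh for small $\epsilon$, we have $\epsilon y\leq u\leq Cy$ for $y>0$.

\emph{Tangential regularity.} Take adapted coordinates for $\rho$ at $x$, on a ball $D$ of fixed radius, and let $t=|\xi|$ be small. On $\Sigma\cap D$ we have $Y=\cO(|z|^3)$, so \eqref{adapted} gives $u\circ T_\xi\leq C(t|z|^2+t^3)$. On $\partial D$ we have $u\circ T_\xi\leq u+Ct$. Hence, for suitable constants,
\[
(1-C't)\bigl(u\circ T_\xi-Ct|z|^2-Ct^3\bigr)
\]
is $\omega$-psh and at most $u$ on $\partial(U\cap D)$. Its maximum with $u$ extends to a competitor in \eqref{env}, so
\[
u\circ T_\xi\leq u+C(tu+t|z|^2+t^3)\quad\text{in }U\cap D.
\]
If $u$ is differentiable at $(x,y)$, its derivatives there along the vector fields $\partial_\xi T_\xi|_{\xi=0}$ are therefore $\cO(y)$. Up to $\cO(y)$, these fields form a basis of the tangent space to $\{\rho=y\}$. It follows that $h(x,y):=u(x,y)/y$ is Lipschitz in $x$, uniformly in $y$.

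\emph{The normal derivative.} Let $A(y)$ be the average of $u(\cdot,y)$ against a smooth bump of width $t$ centered at $x$. The Laplacian of $u$ is bounded below and has no mixed terms in the coordinates $(x,y)$. Integration by parts in $x$ gives $A''\geq-Ct^{-2}$. As $A(0)=0$, the function $A(y)/y+Ct^{-2}y$ increases. Taking $t=y^{1/3}$, we obtain
\[
h(x,y')\leq h(x,y)+Cy^{1/3},\qquad 0<y'<y.
\]
Thus $\sigma:=\lim_{y\downarrow0}h$ exists, and $h\geq\sigma-Cy^{1/3}$. By equicontinuity, the limit is uniform and Lipschitz.

\emph{The Levi form.} In adapted coordinates, remove the pluriharmonic terms of degree at most two from $Q$. As $t\to0$, the plurisubharmonic functions $t^{-2}(Q+u)(tz',t^2z_m)$ converge locally uniformly to $|z'|^2+\sigma(x)Y_+$. Hence $1+\sigma\kappa_k\geq0$.

\emph{The mass.} Since $\MA(u)$ has total mass $\mu(X)$, we have $\MA(u)(\Sigma)=\mu(U)$. Choose a smooth $g$ with $\sigma<g<(1+\epsilon)\sigma$, and put $\alpha=(1+\epsilon)\omega$. For large $A$, the function $r=g\rho+A\rho^2$ is $\alpha$-psh and satisfies $r_+\geq u$ near $\Sigma$. Approximating $r_+$ by smooth convex functions of $r$, we find
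\[
(\alpha+dd^cr_+)^{[m]}(\Sigma)=\int_0^1\int_\Sigma d^cr\wedge(\alpha+t\,dd^cr)^{[m-1]}\,dt .
\]
If two bounded $\alpha$-psh functions are ordered, their Monge--Amp\`ere measures are ordered in the same way on the contact set (Demailly's inequality, see \cite{GZ}). Letting $\epsilon\to0$, we get ``$\geq$'' in \eqref{mass}. Taking $(1-\epsilon)\sigma<g<\sigma$ and $\alpha=\omega$ gives ``$\leq$''.
\end{proof}

\subsection{Exact decomposition}

Fix a small $\gamma>0$ and introduce the scales
\[
\delta:=n^{-\gamma},\qquad \tau:=\delta^{1/4},\qquad \eta:=n^{-12/25},\qquad R:=n^{-2/5}.
\]
Constants $C,c$ do not depend on $n$. The letter $M$ denotes a quantity $C\delta^{-k}$, which may change from line to line, with $k$ depending only on $m$. Finitely many such quantities occur, and we choose $\gamma$ so small that all of them are at most $n^{1/1000}$ for large $n$. We call a smooth function \emph{tame} if each of the finitely many derivatives that we use is bounded by $M$.

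Mollifying $\sigma$, we obtain a tame $g\geq c$ on $X$, with bounded gradient, such that $|g-(1-3\delta)\sigma|\leq\delta^2$ on $\Sigma$. Put $r:=g\rho$. By Proposition~\ref{prop}, $r\leq(1-2\delta)u$ for $0\leq\rho\leq c\delta^3$, and $(1-2\delta)\omega+dd^cr\geq\delta\omega/2$ on the complex tangent spaces of $\Sigma$. If $\varepsilon$ is a sufficiently high power of $\delta$, it follows that
\[
(1-2\delta)\omega+dd^cr+\varepsilon^{-1}dr\wedge d^cr\geq0\quad\text{on }\{|\rho|\leq\sqrt\varepsilon\}.
\]
On the neighborhood $\{r\leq\delta\varepsilon/4\}$ of $K$, define the tame function
\[
v:=\varepsilon(e^{r/\varepsilon}-1).
\]
It satisfies $|v|\leq\delta$ and $|\nabla v|\leq C$. Since $dd^cv=e^{r/\varepsilon}(dd^cr+\varepsilon^{-1}dr\wedge d^cr)$ is negligible for $\rho\leq-\sqrt\varepsilon$, the function $v$ is $(1-\delta)\omega$-psh. Also
\begin{equation}\label{barrier}
(1+\delta/2)v\leq(1-\delta)u\quad\text{on }\{0\leq r\leq\delta\varepsilon/4\}.
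\end{equation}
Hence $v|_K$ and $(1-\delta)u|_U$ glue to a $(1-\delta)\omega$-psh function. By convexity,
\begin{equation}\label{chitheta}
\chi_\theta:=(1-\delta)u+\theta v\one_K\quad\text{satisfies}\quad\omega_{\chi_\theta}\geq\delta\omega,\qquad0\leq\theta\leq1.
\end{equation}
In particular, $\psi_\theta:=u+\theta v\one_K$ is $\omega$-psh. On $K$, put
\[
\omega_\theta:=\omega+\theta\,dd^cv\geq\max(\delta,1-\theta)\,\omega,\qquad
F_\theta:=\log\frac{\omega_\theta^m}{\omega^m},\qquad
\cH_\theta:=\int_KF_\theta\,\omega_\theta^{[m]}.
\]
On $\Sigma$, suppressing the point $x$ from the notation, put $j(t):=gJ(x,gt)$ and $a_\theta:=|\partial v|^2_{\omega_\theta}$. The polynomial $j$ has bounded coefficients, $j\geq M^{-1}$ on $[-R,1]$, and $M^{-1}\leq a_\theta\leq M$. On $\Sigma$ we have
\begin{equation}\label{walls}
d^cv\wedge\omega_\theta^{[m-1]}=j(\theta)\,dS,\qquad
\omega_\theta^{[m]}=\frac{j(\theta)}{a_\theta}\,dv\,dS,\qquad
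a_\theta e^{F_\theta}=g^2J(x,g\theta).
\end{equation}
Stokes' theorem and \eqref{mass} give
\begin{equation}\label{masses}
\int_K\omega_\theta^{[m]}+\int_\Sigma\int_\theta^1j\,dt\,dS=\mu(K)+\int_\Sigma\int_0^1j\,dt\,dS=\mu(X)+\cO(\delta).
\end{equation}

For a weight $w\geq0$, put $\|s\|_w^2:=\int|s|^2w$ and $\cL(w):=-\log\det(\int s_k\bar s_lw)$. The one-point measure is $B_w:=w\sup\{|s|^2:\|s\|_w=1\}$. It has mass $N$, and
\begin{equation}\label{deriv}
\frac{d}{dt}\cL(w_t)=-\int\partial_t\log w_t\,dB_{w_t}.
\end{equation}
Set $w_\theta:=\one_Ke^{-n\theta v}$ and $\theta_\star:=1-\tau$. Write $w_\star,\psi,F,\cH$ for $w_\theta,\psi_\theta,F_\theta,\cH_\theta$ at $\theta=\theta_\star$. Then
\begin{equation}\label{decomp}
-\log\mathcal P_n[U]=\bigl(\cL(w_0)-\cL(w_\star)\bigr)+\cL(w_\star).
\end{equation}

\begin{theorem}[Wall contribution]\label{wall}
As $n\to\infty$,
\begin{align*}
\cL(w_0)-\cL(w_\star)&=n^{m+1}\bigl(\E(u)-\E(\psi)\bigr)-\frac{n^m}2\cH\\
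&\quad+n^m\int_\Sigma\int_0^\sigma J\log\bigl(t\sqrt{2\pi nJ}\bigr)\,dt\,dS+\cO(n^m\delta^{1/5}).
\end{align*}
\end{theorem}

\begin{theorem}[Softened wall]\label{soft}
As $n\to\infty$,
\[
\cL(w_\star)=n^{m+1}\E(\psi)+\frac{n^m}2\bigl(\cH-\E^{\Ric(\omega)}(\psi)\bigr)+\cO(n^m\delta^{1/5}).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Insert both expansions in \eqref{decomp}, and use $\|\psi-u\|_\infty\leq\delta$ and \eqref{mass}. This gives \eqref{expansion} with $c=\gamma/5$.
\end{proof}

\subsection{Uniform asymptotics of the one-point measure}

We use H\"ormander's estimate in the following form \cite[Chapter VIII]{De}. If $\chi$ is bounded and $\omega_\chi\geq M^{-1}\omega$, then every smooth $L^n$-valued $(m,0)$-form $s$ admits a correction $h$ with
\begin{equation}\label{horm}
s-h\in H_n,\qquad\int|h|^2e^{-n\chi}\leq\frac Mn\int|\bar\partial s|_\omega^2e^{-n\chi}.
\end{equation}

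\begin{lemma}[Bulk range]\label{bulk}
Let $\chi$ be bounded with $\omega_\chi\geq M^{-1}\omega$, and let $0\leq w\leq e^{-n\chi}$. Suppose that $\chi$ is tame and $w=e^{-n\chi}$ on the ball of radius $c\eta$ around a point. At that point,
\[
B_w=n^m\MA(\chi)-\tfrac12n^{m-1}\Ric(\omega_\chi)\wedge\omega_\chi^{[m-1]}+\cO(Mn^{m-7/5})\mu .
\]
\end{lemma}

\begin{proof}
In K\"ahler normal coordinates and a suitable trivialization, $Q+\chi=|z|^2+p(z)+\cO(M|z|^5)$, where $p$ has bidegree $(2,2)$ and coefficients $\cO(M)$. On $D=\{|z|<\eta/M\}$, the error changes the weight by a factor $1+\cO(Mn^{-7/5})$. Since $n\eta^2=n^{1/25}$,
\[
I:=\int_De^{-n(|z|^2+p)}dA=n^{-m}\Bigl(1-\frac1{2n}\sum_{k,l}p_{k\bar kl\bar l}+\cO(Mn^{-2})\Bigr).
\]
By invariance under $z\mapsto e^{it}z$, every holomorphic $f$ satisfies $|f(0)|^2I\leq\int_D|f|^2e^{-n(|z|^2+p)}dA$. Thus $B_w\leq(1+Mn^{-7/5})I^{-1}dA$. Conversely, cut off $f=1$ near $\partial D$ and apply \eqref{horm}. The correction has norm $\cO(e^{-n^{1/25}/M})$ and is holomorphic on $\frac12D$, so it is negligible at $0$. Finally, $\sum p_{k\bar kl\bar l}\,dA=-\Ric(\omega_\chi)\wedge\omega_\chi^{[m-1]}$ at $0$.
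\end{proof}

Fix $\theta\in[0,\theta_\star]$ and write $a=a_\theta$. By \eqref{chitheta}, Lemma~\ref{bulk} applies to $w_\theta$ on $K$ outside the collar $\{-\eta\leq v\leq0\}$. In the collar we now use the coordinates $(x,y)$, where $y=-v$ and $x\in\Sigma$ is the nearest point for $\omega_\theta$. Write $B_{w_\theta}=n^mb\,dy\,dS$, and define
\begin{gather*}
Z(s):=\int_0^\infty e^{-n(sy+y^2/2a)}dy,\qquad p_s(y):=\frac{e^{-n(sy+y^2/2a)}}{Z(s)},\\
\underline b(y):=\int_{-R}^{1-\theta}j(\theta+s)p_s(y)\,ds,\qquad \Pi(y):=\int_\R p_s(y)\,ds.
\end{gather*}
For $s\geq0$, the quantity $1/Z(s)$ is comparable to $n(s+(an)^{-1/2})$. For $s\leq0$, the density $p_s$ lies between one and two times the Gaussian density with mean $-as$ and variance $a/n$. Integrating these bounds, we get for $0<y\leq\eta$
\begin{gather}
\min(\underline b,\Pi)\geq\frac1M\Bigl(1+\frac n{(1+ny)^2}\Bigr),\label{low}\\
\Pi\leq M+\frac C{ny^2},\qquad|\Pi'|\leq M\sqrt n+\frac C{ny^3},\qquad
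\int_0^\infty sp_s\,ds\leq\frac C{n^2y^3}+\frac M{n^{3/2}y^2}.\label{up}
\end{gather}

\begin{lemma}[Hard and semi-hard ranges]\label{edge}
Let $y_0:=\delta^{-1/2}/n$ and $y_1:=C(\log n)^2/(n\tau)$, with $C$ large. Uniformly in $x\in\Sigma$ and $\theta\leq\theta_\star$,
\begin{align}
b&\geq(1-Mn^{-1/10})\,\underline b(y),&&0<y\leq\eta,\label{blow}\\
b&\leq(1+Mn^{-1/10})\,j(\theta)\,\Pi(y-y_1),&&y_0\leq y\leq\eta.\label{bup}
\end{align}
\end{lemma}

\begin{proof}
Take adapted coordinates for $v$ at $x$, with the $z_m$-axis $\omega_\theta$-orthogonal to the complex tangent space. Put $q_t:=|z'|^2+t\ell(z')$, so that $g\det q_t=j(t)$. Since $(2\re z_m)^2-2|z_m|^2$ is pluriharmonic, we can trivialize $L$ so that, for $|z|<R$,
\begin{equation}\label{normal}
v=(1+\cO(MR))Y+\cO(MR^3),\qquad Q+\theta v=q_\theta+\frac{Y^2}{2a}+\cO(MR^3).
\end{equation}
The point $P=(x,y)$ has coordinates $(0,-y/2)+\cO(My^2)$. Composing with a map $T_\xi$, $\xi=\cO(My^2)$, and a dilation $(tz',t^2z_m)$, $t=1+\cO(My)$, we may assume that $P=(0,-y/2)$. This preserves \eqref{normal}, and $dA=(1+\cO(M\eta))g\,dy\,dS$ at $P$. Note that $nR^3=(nR^2)^{-1}=n^{-1/5}$.

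\emph{Lower bound.} Define
\[
f(z):=\int_{-R}^{1-\theta}\frac{\det q_{\theta+s}}{Z(s)}e^{ns(z_m-y/2)}ds,\qquad
\Lambda:=f(P)=g^{-1}e^{ny^2/2a}\,\underline b(y).
\]
We have $|e^{nsz_m}|^2=e^{nsY-ns\ell}$. Plancherel's formula in $\operatorname{Im}z_m$, followed by integration in $Y$ and $z'$, gives
\[
\int_{Y<0}|f|^2e^{-n(q_\theta+Y^2/2a)}dA=n^{-m}\Lambda .
\]
Let $\zeta$ be a cutoff supported in $|z|<R$ and equal to $1$ on $|z|<R/2$. There, $K\subset\{Y\leq MR^3\}$. As $Z(s)\geq c/n$ for $s\leq1$, the same computation gives $\|\zeta f\|^2_{w_\theta}\leq(1+Mn^{-1/5})n^{-m}\Lambda$.

By \eqref{barrier}, \eqref{normal} and $u\leq C\rho_+$,
\[
(1-\theta+\delta/4)Y_+-MR^3\leq Q+\chi_\theta-q_\theta-\frac{Y^2}{2a}\leq CY_++MR^3.
\]
For the weight $e^{-n\chi_\theta}$, the region $Y>0$ thus adds at most $C/(n\delta)\leq MZ(s)$ to $Z(s)$. By \eqref{horm}, the correction $h$ of $\zeta f$ has squared norm at most $Mn^{-1/5}n^{-m}\Lambda$. It is holomorphic on the polydisc
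\[
|z'|<M^{-1}n^{-1/2},\qquad |z_m+y/2|<\varrho:=M^{-1}\min(y+1/n,\,n^{-1/2}),
\]
where $n(Q+\chi_\theta)$ is affine up to $\cO(1)$. The submean inequality and \eqref{low} give
\[
|h(P)|^2e^{-ny^2/2a}\leq Mn^{-1}\varrho^{-2}n^{-1/5}\Lambda\leq Mn^{-1/5}\underline b\,\Lambda .
\]
Hence $|h(P)|\leq Mn^{-1/10}\Lambda$, and testing with $\zeta f-h$ proves \eqref{blow}.

\emph{Upper bound.} Let $D'=\{|z'|^2<(\log n)^2/(n\tau)\}$ and $D=\{|z_m|<R/2,\ 2\re z_m<-y_1\}$. Since $|\ell|\leq C|z'|^2$, \eqref{normal} shows that $D'\times D\subset K$. On this set we may replace $Y^2/2a$ in \eqref{normal} by $V:=(2\re z_m+y_1)^2/2a$. As $q_\theta\geq\tau|z'|^2$, the submean inequality in $z'$ gives, for $s=f\,dz\in H_n$,
\[
\|s\|_{w_\theta}^2\geq(1-Mn^{-1/5})\frac{n^{1-m}}{\det q_\theta}\,I,\qquad I:=\int_D|f(0,z_m)|^2e^{-nV}dA .
\]
Cut off $f(0,\cdot)$ at scale $R$ and apply H\"ormander's estimate on the half-plane $\{2\re z_m<-y_1\}$ with weight $e^{-nV}$. The correction $h$ has squared norm at most $Mn^{-1/5}I$. As above, $|h|^2e^{-nV}\leq Mn^{-1/5}\,n\Pi(y-y_1)I$ at $P$. By the Paley--Wiener and Plancherel theorems, the weighted Bergman kernel of the half-plane at $P$ is $n\Pi(y-y_1)$. Therefore $|f|^2e^{-nV}\leq(1+Mn^{-1/10})\,n\Pi(y-y_1)I$ at $P$, which proves \eqref{bup}.
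\end{proof}

\section{Proof of the wall asymptotics}\label{s4}

\begin{lemma}[Contribution of the collar]\label{collar}
Uniformly for $\theta\leq\theta_\star$,
\[
-n\int_\Sigma\int_0^\eta y\Bigl(b-\frac{j(\theta)}a\Bigr)dy\,dS=\int_\Sigma W(\theta)\,dS+\cO(\delta^{1/5}),
\]
where
\[
W(\theta):=j(\theta)\Bigl[\frac12-\log\bigl((1-\theta)\sqrt{2\pi a_\theta n}\bigr)\Bigr]-\int_\theta^1\frac{j(t)-j(\theta)}{t-\theta}\,dt .
\]
\end{lemma}

\begin{proof}
We first replace $b$ by $\underline b$. We have $\int_0^\eta\underline b\,dy=\int_\theta^1j\,dt+\cO(R)$. Since $B_{w_\theta}$ has mass $N$, Lemma~\ref{bulk} and \eqref{masses} give $\iint(b-\underline b)\,dy\,dS=\cO(\delta)$. By \eqref{blow}, the same bound holds for $\iint|b-\underline b|$. The range $y\leq y_0$ therefore contributes $\cO(\delta^{1/2})$ to $n\iint y|b-\underline b|$.

For $y\geq y_0$, comparison of the definitions gives
\[
|j(\theta)\Pi-\underline b|\leq\frac C\tau\int_0^\infty sp_s\,ds+CR\,\Pi .
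\]
Here we used that $j$ is Lipschitz, that $1-\theta\geq\tau$, and that the range $s<-R$ is exponentially small. Combining this with Lemma~\ref{edge} and \eqref{up}, we obtain
\[
n\int_{y_0}^\eta y|b-\underline b|\,dy\leq Mn^{-1/10}n\eta^2+\frac{Cy_1}{y_0}+\frac C{\tau ny_0}=\cO(\delta^{1/5}).
\]

It remains to integrate $\underline b$. Put $s_0=-\eta/2a$, and note that $n\int_0^\infty yp_s\,dy=-\partial_s\log Z$. Up to $\cO(M/n)$,
\[
\int_{s_0}^{1-\theta}n\int_0^\eta yp_s\,dy\,ds=\log\frac{Z(s_0)}{Z(1-\theta)}=\frac{n\eta^2}{8a}+\log\bigl((1-\theta)\sqrt{2\pi an}\bigr).
\]
For $s<s_0$, the density $p_s$ is Gaussian up to an exponentially small error. If $\xi$ is centered normal with variance $a/n$, this range contributes
\[
\frac na\,\mathbb E\int_{\eta/2+\xi}^{\eta}y\,dy=\frac{3n\eta^2}{8a}-\frac12 .
\]
Finally, $n\int_0^\eta yp_s\,dy=s^{-1}(1+\cO(M/ns^2))$ for $s\geq R$, and this integral is always at most $n\eta$. Hence
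\[
\int_{-R}^{1-\theta}\bigl(j(\theta+s)-j(\theta)\bigr)\,n\int_0^\eta yp_s\,dy\,ds=\int_\theta^1\frac{j(t)-j(\theta)}{t-\theta}\,dt+\cO(n^{-1/4}).
\]
Adding $j(\theta)$ times the first two contributions to the third proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wall}]
In the collar, $\omega_\theta^{[m]}=(1+\cO(M\eta))j(\theta)a^{-1}dy\,dS$. By \eqref{deriv} and Lemmas~\ref{bulk} and~\ref{collar},
\[
n^{-m}\frac{d}{d\theta}\cL(w_\theta)=n\int_Kv\,\omega_\theta^{[m]}-\frac12\int_Kv\Ric(\omega_\theta)\wedge\omega_\theta^{[m-1]}+\int_\Sigma W\,dS+\cO(\delta^{1/5}).
\]
The first integral is $\frac d{d\theta}\E(\psi_\theta)$, because $v\one_K$ vanishes on $\overline U$. In the second, $-\Ric(\omega_\theta)=dd^cF_\theta-\Ric(\omega)$, and $\Ric(\omega)$ contributes $\cO(\delta)$. Green's formula and \eqref{walls} give
\[
\int_Kv\,dd^cF_\theta\wedge\omega_\theta^{[m-1]}=\frac{d\cH_\theta}{d\theta}-\int_\Sigma(F_\theta+1)j(\theta)\,dS .
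\]
Integrate over $0\leq\theta\leq\theta_\star$. In the terms on $\Sigma$ we may extend the range to $[0,1]$ at a cost $\cO(\tau\log n)$. Fubini's theorem yields
\[
\int_0^1\int_\theta^1\frac{j(t)-j(\theta)}{t-\theta}\,dt\,d\theta=\int_0^1j(t)\log\frac t{1-t}\,dt .
\]
Therefore, by \eqref{walls},
\begin{align*}
\int_0^1\Bigl(W-\frac{F_\theta+1}2j\Bigr)d\theta&=-\int_0^1j(t)\log\Bigl(t\sqrt{2\pi na_te^{F_t}}\Bigr)dt\\
&=-\int_0^gJ\log\bigl(t\sqrt{2\pi nJ}\bigr)dt .
\end{align*}
Replacing $g$ by $\sigma$ costs $\cO(\delta\log n)$, and the theorem follows.
\end{proof}

\section{Proof of the asymptotics for the softened wall}\label{s5}

We abbreviate $\cL[\chi]:=\cL(e^{-n\chi})$. A path $(\chi_t)_{0\leq t\leq1}$ is a \emph{subgeodesic} if $(x,t)\mapsto\chi_{\re t}(x)$ is $\omega$-psh jointly in $x$ and complex $t$. We use the following known facts.

\begin{theorem}[\cite{Cn,Bn,BeBe}]\label{geo}
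Let $\chi_0,\chi_1$ be smooth and strictly $\omega$-psh. The supremum $\chi_t$ of all subgeodesics lying below $\chi_0,\chi_1$ at the endpoints is $C^1$ on $X\times[0,1]$ and joins $\chi_0$ to $\chi_1$. Its initial velocity $\dot\chi$ satisfies $\|\dot\chi\|_\infty\leq\|\chi_1-\chi_0\|_\infty$. Along this geodesic, $\E$ is affine, $\cL[\,\cdot\,]$ is convex, and $\E^\alpha$ is convex for every smooth closed $\alpha\geq0$.
\end{theorem}

\subsection{A smooth reference potential}

The following lemma provides a potential to which Lemma~\ref{bulk} applies everywhere. Its curvature is large, but (ii) says that the curvature term has a favorable sign.

\begin{lemma}\label{ref}
There is a tame $\varphi$ with $\omega_\varphi\geq M^{-1}\omega$ and $\|\varphi-\psi\|_\infty\leq\delta$ such that $G:=\log(\MA(\varphi)/\mu)$ has the following properties.
\begin{enumerate}
\item[(i)] $\cH_\varphi:=\int G\,\MA(\varphi)\geq\cH-C\tau\log n$.
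\item[(ii)] If $\chi_0,\chi_1$ are as in Theorem~\ref{geo}, with $\|\chi_0-\varphi\|_{C^2}\leq M/n$ and $\|\chi_1-\psi\|_\infty\leq C(\log n)/n$, then $\int\dot\chi\,dd^cG\wedge\omega_\varphi^{[m-1]}\geq-C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{masses}, $\MA(\psi)(\overline U)=\cO(\tau)$. Since $M^{-1}\leq e^F\leq M$, there is a tame cutoff $\zeta$, supported in $K$ at distance at least $1/M$ from $\Sigma$, such that
\begin{equation}\label{small}
\MA(\psi)(\{\zeta<1\})=\cO(\tau).
\end{equation}
The tame function $f:=\zeta F-(1-\zeta)\log n$ satisfies $\int e^fd\mu\leq\mu(X)+C/n$ and $\int f\MA(\psi)=\cH+\cO(\tau\log n)$. Let $\beta$ be a power of $1/\delta$ with $\beta\geq\delta^{-2}\|f\|_{C^2}$.

The function $\psi$ is Lipschitz, uniformly in $n$. Convolve it at scale $\beta^{-4}$ in finitely many charts, lower each result smoothly by $\beta^{-2}$ near the boundary of its chart, take a regularized maximum \cite[Section I.5]{De}, and multiply by $1-C\beta^{-2}$. This gives a tame $\psi^*$ with
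\[
\|\psi^*-\psi\|_\infty\leq C\beta^{-2},\qquad\omega^*:=\omega_{\psi^*}\geq\beta^{-2}\omega .
\]
By the Aubin--Yau theorem, there is a smooth strictly $\omega$-psh $\varphi$ with
\[
\MA(\varphi)=e^{\beta(\varphi-\psi^*)}\mu,\qquad\text{that is,}\quad G=\beta(\varphi-\psi^*).
\]
At the extrema of $G$, comparison of $\omega_\varphi$ with $\omega^*$ gives $M^{-1}\leq e^G\leq M$. Hence $\|\varphi-\psi\|_\infty\leq(\log n)/\beta$.

We check that the standard a priori estimates \cite{PSS} are polynomial in $1/\delta$. We have $\Ric(\omega_\varphi)=\Ric(\omega)-\beta(\omega_\varphi-\omega^*)$. The Aubin--Yau inequality therefore reads
\[
\Delta_\varphi\bigl(\log\tr_\omega\omega_\varphi-A\varphi\bigr)\geq\beta\Bigl(1-\frac{\tr_\omega\omega^*}{\tr_\omega\omega_\varphi}\Bigr)-Am,
\]
with $A$ depending only on $\omega$. As $\varphi$ is uniformly bounded, the maximum principle gives $\omega_\varphi\leq M\omega$, and then $\omega_\varphi\geq M^{-1}\omega$. Let $S=|\nabla^\omega\omega_\varphi|^2_{\omega_\varphi}$. The Ricci form is $\cO(M)$ and its gradient is $\cO(M(1+\sqrt S))$, so Calabi's identity and the Aubin--Yau identity give
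\[
\Delta_\varphi S\geq-M(S+1),\qquad\Delta_\varphi\tr_\omega\omega_\varphi\geq S/M-M .
\]
The maximum principle for $S+2M^2\tr_\omega\omega_\varphi$ bounds $S$ by a power of $M$. Schauder estimates on balls whose radius is a small power of $1/M$ now show that $\varphi$ is tame.

(i) Integrating $Ge^G\geq fe^G+e^G-e^f$ gives $\cH_\varphi\geq\int f\MA(\varphi)-C/n$. By integration by parts,
\[
\Bigl|\int f\,\bigl(\MA(\varphi)-\MA(\psi)\bigr)\Bigr|\leq C\|f\|_{C^2}\|\varphi-\psi\|_\infty\leq\delta .
\]

(ii) Put $\mathcal J:=\E^{\omega^*}-m\E$. Its differential at $\chi$ is $(\omega^*-\omega_\chi)\wedge\omega_\chi^{[m-1]}$. Along a segment $\psi^*+th$, its derivative is $t\int dh\wedge d^ch\wedge\omega_{\psi^*+th}^{[m-1]}\geq0$, so $\psi^*$ minimizes $\mathcal J$. Moreover, $\mathcal J$ is uniformly Lipschitz, and it is convex along geodesics. Since $dd^cG=\beta(\omega_\varphi-\omega^*)$,
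\begin{align*}
\int\dot\chi\,dd^cG\wedge\omega_\varphi^{[m-1]}&\geq\beta\bigl(\mathcal J(\chi_0)-\mathcal J(\chi_1)\bigr)-\frac Mn\\
&\geq-C\beta\|\chi_1-\psi^*\|_\infty-\frac Mn\geq-C\delta.\qedhere
\end{align*}
\end{proof}

Let $B$ be the one-point measure of $e^{-n\varphi}$. By Lemma~\ref{bulk},
\begin{equation}\label{Bphi}
n^{-m}B=\MA(\varphi)+\frac1{2n}\bigl(dd^cG-\Ric(\omega)\bigr)\wedge\omega_\varphi^{[m-1]}+\cO(Mn^{-7/5})\mu .
\end{equation}
The second term is $1/2n$ times the differential of $\cH_\varphi-\E^{\Ric(\omega)}(\varphi)$. The same expansion holds along the path $t\varphi$, $0\leq t\leq1$, so \eqref{deriv} gives
\begin{equation}\label{Lphi}
\cL[\varphi]=n^{m+1}\E(\varphi)+\frac{n^m}2\bigl(\cH_\varphi-\E^{\Ric(\omega)}(\psi)\bigr)+\cO(n^m\delta).
\end{equation}
Cauchy's estimates on balls of radius $(Mn)^{-1/2}$ show that the remainder in \eqref{Bphi} is $\cO(Mn^{10})$ in $C^{20}$. By interpolation it is $\cO(Mn^{-1/4})$ in $C^2$. Hence
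\begin{equation}\label{C2}
\log\frac B{n^m\mu}=G+\cO(Mn^{-1/4})\quad\text{in }C^2(X).
\end{equation}

\subsection{The lower bound}

Take $\chi_0=\varphi$, and a smooth strictly $\omega$-psh $\chi_1$ with $\|\chi_1-\psi\|_\infty\leq n^{-2}$. Since $w_\star\leq e^{-n\psi}$, Theorem~\ref{geo} gives
\[
\cL(w_\star)\geq\cL[\chi_1]-\frac Nn\geq\cL[\varphi]+n\int\dot\chi\,dB-\frac Nn .
\]
Here $\|\dot\chi\|_\infty\leq2\delta$ and $\int\dot\chi\MA(\varphi)=\E(\chi_1)-\E(\varphi)$. By \eqref{Bphi} and Lemma~\ref{ref}(ii),
\begin{equation}\label{lower}
\cL(w_\star)\geq\cL[\varphi]+n^{m+1}\bigl(\E(\psi)-\E(\varphi)\bigr)-Cn^m\delta .
\end{equation}

\subsection{The upper bound}

Choose a basis $(e_k)$ of $H_n$ which is orthonormal for $e^{-n\varphi}$ and orthogonal for $w_\star$, with $\|e_k\|^2_{w_\star}=e^{-\lambda_k}$. Fix $A\geq0$ with $\Ric(\omega)\geq-A\omega$, and put $n':=n+A$. Then
\[
\Gamma_t:=\frac1{n'}\log\frac{\sum_ke^{t\lambda_k}|e_k|^2}{n^m\mu}
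\]
is a subgeodesic, and
\begin{equation}\label{trace}
\cL(w_\star)-\cL[\varphi]=\sum_k\lambda_k=n'\int\dot\Gamma_0\,dB .
\end{equation}
By \eqref{C2}, its endpoints are
\begin{equation}\label{ends}
\Gamma_0=\varphi+\frac{G-A\varphi+\cO_{C^2}(Mn^{-1/4})}{n'},\qquad
\Gamma_1=\psi+\frac{\log\mathfrak b-A\psi}{n'},
\end{equation}
where $\mathfrak b:=\sup\{|s|^2e^{-n\psi}/(n^m\mu):\|s\|_{w_\star}=1\}$. On the set $\{\zeta=1\}$ of \eqref{small}, Lemma~\ref{bulk} gives $\log\mathfrak b=F+\cO(M/n)$.

We claim that $\mathfrak b\leq Cn^m$ on $X$. Normalize $s\in H_n$ by $\max_K|s|^2e^{-n\psi}/\mu=1$. As $\psi\leq0$ on $K$, the function $\frac1{n'}\log(|s|^2/\mu)$ competes in \eqref{env}. Thus $|s|^2e^{-n\psi}/\mu\leq C$ on $X$. Since $\psi$ is uniformly Lipschitz, Cauchy's estimate shows that $|s|^2e^{-n\psi}/\mu\geq c$ within distance $c/n$ of the maximum point in $K$. Hence $\|s\|_{w_\star}^2\geq cn^{-2m}$, as claimed.

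Now let $\chi_0=\Gamma_0$. Let $\chi_1$ be smooth and strictly $\omega$-psh, and exceed $\max(\Gamma_1,\psi-2(\log n)/n)$ by at most $n^{-2}$. Lemma~\ref{ref}(ii) applies to this pair, and $\|\dot\chi\|_\infty\leq2\delta$. Since $\Gamma_t\leq\chi_t$ with equality at $t=0$, we have $\dot\Gamma_0\leq\dot\chi$. By \eqref{Bphi} and \eqref{ends},
\begin{align*}
n^{-m}B&=\MA(\chi_0)-\frac1{2n}dd^cG\wedge\omega_\varphi^{[m-1]}\\
&\quad+\frac1n\Bigl(A\,dd^c\varphi-\frac12\Ric(\omega)\Bigr)\wedge\omega_\varphi^{[m-1]}+\cO(Mn^{-5/4})\mu .
\end{align*}
The third term has total variation $\cO(1/n)$. The second has the opposite sign to its counterpart in \eqref{Bphi}, so Lemma~\ref{ref}(ii) now gives an upper bound. From \eqref{trace},
\[
\cL(w_\star)-\cL[\varphi]\leq n^mn'\bigl(\E(\chi_1)-\E(\chi_0)\bigr)+Cn^m\delta .
\]
Concavity of $\E$ at $\psi$, together with \eqref{small} and the estimates on $\mathfrak b$, gives the first of the following relations. The second follows from \eqref{ends}:
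\begin{align*}
n'\E(\chi_1)&\leq n'\E(\psi)+\cH-A\int\psi\MA(\psi)+C\tau\log n,\\
n'\E(\chi_0)&=n'\E(\varphi)+\cH_\varphi-A\int\varphi\MA(\varphi)+\cO(\delta).
\end{align*}
By integration by parts, the two integrals differ by $\cO(\|\varphi-\psi\|_\infty)$. We conclude that
\begin{equation}\label{upper}
\cL(w_\star)\leq\cL[\varphi]+n^{m+1}\bigl(\E(\psi)-\E(\varphi)\bigr)+n^m(\cH-\cH_\varphi)+Cn^m\tau\log n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{soft}]
Insert \eqref{Lphi} in \eqref{lower} and \eqref{upper}. Up to $\cO(\tau\log n)$,
\[
\tfrac12\cH_\varphi\leq n^{-m}\cL(w_\star)-n\E(\psi)+\tfrac12\E^{\Ric(\omega)}(\psi)\leq\cH-\tfrac12\cH_\varphi .
\]
By Lemma~\ref{ref}(i), the middle expression is $\frac12\cH+\cO(\tau\log n)$.
\end{proof}

\section{Proof of the asymptotics for polynomial ensembles}\label{s6}

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $\Omega$ be a bounded neighborhood of $\overline U$ as in the statement. Let $\zeta$ be a cutoff which is $0$ near $\overline U$ and $1$ outside a compact subset of $\Omega$. The envelope $\check Q$ is continuous, so for small $\epsilon$ and large $A$ the function
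\[
\max\bigl(\check Q+\epsilon\zeta\log(1+|z|^2),\ 2\log(1+|z|^2)-A\bigr)
\]
is continuous and strictly plurisubharmonic. By Richberg's theorem \cite[Section I.5]{De}, it can be smoothed without change near $\overline U$ and near infinity. We obtain a positive metric on $\cO(2)\to\mathbb P^m$ whose weight equals $Q$ on a neighborhood $\Omega'$ of $\overline U$. The coefficients \eqref{C12}--\eqref{C3} depend only on the data on $\overline U$. It therefore suffices to compare this compact model with the polynomial model.

In both models, with $w^t:=\one_K+e^{-t}\one_U$, formula \eqref{deriv} gives
\[
\log\mathcal P_n[U]=-\int_0^\infty B_{w^t}(U)\,dt .
\]
The Bernstein--Walsh inequality gives $\int_U|s|^2\leq e^{Cn}\int_K|s|^2$, so the integrand is at most $N\min(1,e^{Cn-t})$. It is thus enough to show that the two measures $B_{w^t}$ agree on $U$ up to a factor $1+\cO(n^{-2})$, uniformly in $t$.

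For $\bar\partial$-data supported in $\Omega'$, estimate \eqref{horm} holds in both models with $M=C$ and $\chi=-\xi$, whenever $\xi$ is small in $C^2$ and constant outside $\Omega'$. In the polynomial model we use H\"ormander's estimate with weight $n(\check Q-\xi)$: entire functions in $L^2(e^{-n\check Q})$ are polynomials of degree less than $n$.

Fix $x\in U$ and one of the models. Let $s$ be extremal at $x$, with $\|s\|_{w^t}=1$. Since $w^t\leq1$, the proof of Lemma~\ref{bulk} gives $|s|^2\geq cn^m\mu$ at $x$. Choose cutoffs $\zeta_1,\zeta_2,\dots$ which vanish near $\overline U$ and equal $1$ outside a compact subset of $\Omega'$, with $\zeta_k=1$ near $\operatorname{supp}\zeta_{k+1}$. Put $I_k:=\int\zeta_k|s|^2$. Let $h$ be the correction of $\zeta_{k+1}s$ for a function $\xi\geq0$ which vanishes on $\operatorname{supp}\zeta_{k+1}$ and is a positive constant on $\{\zeta_k<1\}$. Then $\int|h|^2e^{n\xi}\leq CI_k/n$, and in particular $h(x)$ is exponentially small. By the reproducing property of $s$,
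\[
I_{k+1}=\langle\zeta_{k+1}s-h,s\rangle_{w^t}+\langle h,s\rangle_{w^t}\leq Cn^{-1/2}I_k+Ce^{-cn}.
\]
Hence $I_9=\cO(n^{-4})$. Now regard $(1-\zeta_{10})s$ as a section in the other model. Its correction has squared norm $\cO(n^{-5})$, and by the submean inequality it changes the value at $x$ by a factor $1+\cO(n^{-2})$. This gives one of the two required inequalities, and exchanging the models gives the other.
\end{proof}

\end{document}
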